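\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\zz}{\langle z\rangle}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}

\allowdisplaybreaks

\title[No extinction in finite time]
{No extinction in finite time for suitable Leray--Hopf solutions
in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the unforced three-dimensional Navier--Stokes equations in a smooth
bounded domain with the no-slip condition. We prove that a non-zero Leray--Hopf
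solution which satisfies the local energy inequality in the interior never
comes to rest in finite time. No scale-invariant bound is assumed, and no local
energy inequality is assumed at the wall. The proof rests on a Carleman
estimate for drifts that are only square integrable in time. As an application,
we bound the energy from below by a decaying exponential, uniformly over
compact sets of non-zero initial values.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Om$ is a bounded connected open subset of $\R^3$ with $C^\infty$
boundary, and $\|\cdot\|$ is the norm of $L^2(\Om)$. The closures in $L^2$ and
$H^1$ of the divergence-free fields in $C_0^\infty(\Om)$ are written
$L^2_\sigma$ and $H^1_{0,\sigma}$. We study
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\pa_tu-\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \dv u=0
 &\mbox{in }\Om\times(0,\infty),\\
u=0\ \mbox{ on }\pa\Om\times(0,\infty),\qquad u(0)=u_0\in L^2_\sigma,&
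\end{array}\right.
\end{equation}
and we put
$$
\om=\rot u,\qquad E(t)=\|\nabla u(t)\|^2\in[0,\infty],\qquad P=\pa_t-\Delta .
$$

By a \emph{suitable Leray--Hopf solution} we mean a weak solution
$u\in C_w([0,\infty);L^2_\sigma)\cap L^2(0,\infty;H^1_{0,\sigma})$ with two
properties. First,
\begin{equation}\label{EI}
\|u(t)\|^2+2\int_{t'}^tE\le\|u(t')\|^2\quad\mbox{for all }t\ge t'
\end{equation}
holds for $t'=0$ and for almost every $t'>0$. Second, with a pressure
$p\in L^{3/2}_{\rm loc}(\Om\times(0,\infty))$,
\begin{equation}\label{LEI}
P|u|^2+\dv\big((|u|^2+2p)u\big)+2|\nabla u|^2\le0
\quad\mbox{in }\mathcal D'(\Om\times(0,\infty)).
\end{equation}
Condition \eqref{LEI} is imposed in the interior only. Such solutions exist for
every $u_0\in L^2_\sigma$ (Caffarelli, Kohn and Nirenberg \cite{CKN}, Sohr and
von Wahl \cite{SW}). Their energy decays at least exponentially. Our concern is
whether it can decay faster.

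\medskip\noindent
{\bf Extinction in finite time.}
{\it Can a solution with $u_0\ne0$ satisfy $u(T)=0$ for some $T<\infty$?}

\medskip\noindent
{\bf Lower bound for the energy.}
{\it Is $\|u(t)\|\ge ce^{-Ct}$, with constants $c,C>0$ that are common to all
the solutions starting from $u_0\neq0$?}
\medskip

For strong solutions the answers are classical. Extinction is excluded by
analyticity (Masuda \cite{Ma}) or by logarithmic convexity (Agmon and Nirenberg
\cite{AN}, Bardos and Tartar \cite{BT}). Foias and Saut \cite{FS} showed that a
non-zero global strong solution decays exactly exponentially; see also the
survey \cite{FHS}. A weak solution is strong for large times, but these
arguments do not cross a singular time. They leave open the possibility that
the solution is already zero when it becomes strong.

In the whole space one can cross singular times by the method of Escauriaza,
Seregin and \v Sver\'ak \cite{ESS}. There the solution is regular near
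infinity, and backward uniqueness holds for the vorticity in the exterior of a
ball. Lei, Yang and Yuan \cite{LYY} treat non-zero final values for bounded
mild solutions in $\R^3$. In a bounded domain, this method needs a rescaling
around the singular point in order to create a neighbourhood of infinity, and
the rescaling needs a scale-invariant bound such as $u\in L^\infty(0,T;L^3)$.
We refer to Seregin \cite{Se}, Mikhailov and Shilkin \cite{MS} and Albritton
and Barker \cite{AB} for boundary points, and to Tao \cite{T2} and Barker and
Prange \cite{BP} for quantitative results under such bounds. The energy
inequality gives no bound of this kind. To our knowledge, both questions have
remained open in bounded domains, even for a solution that is smooth before $T$.

We answer both for suitable Leray--Hopf solutions. The article contains:
\begin{itemize}
\item a Carleman estimate which absorbs drifts in $L^2_tL^\infty_x$
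(Theorem \ref{thm1});
\item the absence of extinction, with singularities allowed in the interior and
on the wall (Theorem \ref{thm2});
\item a uniform exponential lower bound for the energy (Theorem \ref{thm3}).
\end{itemize}

We begin with the Carleman estimate. Let $D\subset\R^3$ be bounded and open and
let $I=(t_-,t_+)$. Let $\va$ be a real function such that $\pa_x^\alpha\va$ and
$\pa_x^\alpha\pa_t\va$ are continuous on $\overline{D\times I}$ for
$|\alpha|\le4$, and $\pa_t^2\va\in L^1(I;L^\infty(D))$. Put
$$
K_\va=\pa_t^2\va+4\nabla\va\cdot\nabla\pa_t\va
+4\nabla^2\va(\nabla\va,\nabla\va)-\Delta^2\va .
$$

\begin{theorem}[Carleman estimate]\label{thm1}
Let $0\le b\in L^1(I)$, $\gamma(t)=\exp(-\int_{t_-}^tb)$ and $\kappa\ge0$. Let
$w\in C^1(\overline I;C^2(\overline D))$ have compact support in
$D\times\overline I$, with $w(t_\pm)=0$. Assume that almost everywhere on the
support of $w$,
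\begin{equation}\label{convex}
\nabla^2\va\ge-\frac b8\,{\rm Id},\qquad
K_\va\ge b\,\big(2|\nabla\va|^2+\pa_t\va+\kappa^2\big).
\end{equation}
Then
$$
\int_{D\times I}\gamma\, b\,(|\nabla w|^2+\kappa^2|w|^2)e^{2\va}dxdt
\le2\int_{D\times I}\gamma\,|Pw|^2e^{2\va}dxdt .
$$
\end{theorem}

The proof is a variant of the usual computation of logarithmic convexity
(\cite{AN}, and Escauriaza, Kenig, Ponce and Vega \cite{EKPV}). The work lies
in constructing a weight that satisfies \eqref{convex} when $b$ is merely
integrable. Our main result is the following.

\begin{theorem}[no extinction]\label{thm2}
Let $u$ be a suitable Leray--Hopf solution of \eqref{NS} with $u_0\ne0$. Then
$u(T)\ne0$ for every $T>0$. More precisely, $\rot u(T)$ does not vanish
identically on any non-empty open subset of $\Om$.
\end{theorem}

\begin{remark}
By weak--strong uniqueness, a maximal strong solution extends to a suitable
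Leray--Hopf solution. Hence a strong solution cannot blow up, in the interior
or on the wall, while converging weakly to zero.
\end{remark}

\begin{theorem}[lower bound for the energy]\label{thm3}
Let $\mathcal K$ be a compact subset of $L^2_\sigma\setminus\{0\}$.

{\rm(i)} There are constants $c,C>0$, depending only on $\Om$ and $\mathcal K$,
such that every suitable Leray--Hopf solution with $u_0\in\mathcal K$ satisfies
$$
\|u(t)\|\ge ce^{-Ct}\quad\mbox{for all }t\ge0 .
$$

{\rm(ii)} For each such solution there is an eigenvalue $\lambda$ of the Stokes
operator such that $e^{\lambda t}u(t)$ converges in $L^2(\Om)$ to a non-zero
eigenfunction as $t\to\infty$.
\end{theorem}

Uniqueness is not assumed, so (i) has content even when $\mathcal K$ is a single
point. For non-uniqueness of unforced suitable Leray--Hopf solutions, see Hou,
Qin, Song and Zhang \cite{HQSZ}.

\medskip\noindent
{\bf Obstruction to an interior argument.}
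If $H$ is harmonic and $g(T)=0$, then $u=g(t)\nabla H(x)$ solves the
differential equations in \eqref{NS} and is at rest at time $T$. Likewise, the
heat equation can be steered to zero by boundary values, and $\om$ satisfies no
local boundary condition. So interior regularity at time $T$ would not suffice
for Theorem \ref{thm2}. One must also show that singularities on the wall
cannot act as a boundary control.

\medskip
The proof compares two lengths. Suppose $u(T)=0$, and let $\tau=T-t$ be small.
The energy inequality provides times at which $u$ is regular on a length
$\ell\gg\tau\log(1/\tau)$. At suitably chosen times of this kind, Theorem
\ref{thm1} shows that $\om$ decays like $e^{-cd/\tau}$, up to powers of $\tau$,
at distance $d$ from the region where it is large. The decay sets in on a
length much shorter than $\ell$. Hence that region cannot have an edge inside
$\Om$, and at the wall it is a layer of thickness $o(\ell)$. By the no-slip
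condition, $u$ is then small in $L^3(\Om)$, and so it is strong up to $T$.

Several ingredients come from earlier work. Taking $\rot$ to remove the
pressure and applying a parabolic Carleman estimate to $\om$ is a known device;
see \cite{ESS} and Imanuvilov, Lorenzi and Yamamoto \cite{ILY}. Lemma
\ref{lem1} is a form of the $L^1_tL^\infty_x$ bound of Foias, Guillop\'e and
Temam \cite{FGT}. Tao \cite{T1} used that bound to limit the speed at which
enstrophy spreads, and Lemma \ref{lem4} is a pointwise statement in the same
spirit. Level surfaces that avoid the singular set appear in Neustupa and Penel
\cite{NP}. Weights whose convexity is adapted to rough coefficients appear in
Koch and Tataru \cite{KT}.

Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 2, 3
and 4. Section 5 describes what is left open, and Section 6 contains the proofs
of some auxiliary statements.

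\section{Proof of Theorem 1}

We may assume that $w$ is scalar. Put $v=e^\va w$, $f=e^\va Pw$ and
$q=|\nabla\va|^2+\pa_t\va$. Then
$$
\pa_tv=\mathcal Sv+\mathcal Av+f,\qquad
\mathcal S=\Delta+q,\qquad \mathcal A=-2\nabla\va\cdot\nabla-\Delta\va .
$$
With $(\cdot,\cdot)$ the scalar product of $L^2(D)$, integration by parts gives
\begin{align*}
2(qv,\mathcal Av)&=2\int_D(\nabla q\cdot\nabla\va)\,v^2dx,\\
2(\Delta v,\mathcal Av)&=\int_D\big(4\nabla^2\va(\nabla v,\nabla v)
-(\Delta^2\va)v^2\big)dx .
\end{align*}
Since $K_\va=\pa_tq+2\nabla q\cdot\nabla\va-\Delta^2\va$, the absolutely
continuous function $J(t)=(\mathcal Sv,v)=\int_D(qv^2-|\nabla v|^2)dx$
satisfies
\begin{align*}
J'&=2(\mathcal Sv,\mathcal Sv+f)
+\int_D\big(K_\va v^2+4\nabla^2\va(\nabla v,\nabla v)\big)dx\\
&\ge-\frac12\int_Df^2dx+\int_D\Big(K_\va v^2-\frac b2|\nabla v|^2\Big)dx .
\end{align*}
By \eqref{convex} and
$e^{2\va}|\nabla w|^2\le2|\nabla v|^2+2|\nabla\va|^2v^2$,
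\begin{align*}
J'-bJ+\frac12\int_Df^2dx
&\ge b\int_D\Big(\frac12|\nabla v|^2+(|\nabla\va|^2+\kappa^2)v^2\Big)dx\\
&\ge\frac b4\int_D(|\nabla w|^2+\kappa^2w^2)e^{2\va}dx .
\end{align*}
Multiply by $\gamma$ and integrate over $I$. Since
$\gamma(J'-bJ)=(\gamma J)'$ and $J(t_\pm)=0$, the theorem follows.
\hfill$\blacksquare$

\section{Proof of Theorem 2}

We fix $T>0$ and assume that $\om(T)=0$ on a non-empty open subset of $\Om$, in
the sense of distributions. We must prove that $u_0=0$.

\subsection{Known results and two auxiliary estimates}
We call $t'$ a \emph{starting time} if \eqref{EI} holds for it. We call $u$
\emph{strong} on an interval if it belongs locally to
$C_tH^1_{0,\sigma}\cap L^2_tH^2$ there. A point of $\Om\times(0,\infty)$ is
\emph{regular} if $u$ is bounded in a neighbourhood of it. The other points
form the singular set $\Sigma$, which is closed in $\Om\times(0,\infty)$.

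\smallskip\noindent
{\bf (F1)} (Strong solutions; \cite{RRS}, \cite{GM}.) There are $c_1,\ep_1>0$,
depending only on $\Om$, with the following property. If $t'$ is a starting
time and $E(t')\le Y<\infty$, then $u$ is strong on $[t',t'+c_1Y^{-2}]$ and
$E\le2Y$ there. If in addition $\|u(t')\|_{L^3(\Om)}\le\ep_1$, then $u$ is
strong on $[t',\infty)$.

\smallskip\noindent
{\bf (F2)} (Logarithmic convexity; \cite{BT}.) While $u$ is strong and
non-zero, the quotient $N=E/\|u\|^2$ satisfies
$N'\le\frac12\|u\|_{L^\infty}^2N$ and $(\log\|u\|)'=-N$. In particular, if $u$
is strong on $[t',T]$ and $u(T)=0$, then $u=0$ on $[t',T]$.

\smallskip\noindent
{\bf (F3)} (Partial regularity; \cite{CKN}, \cite{Lin}.) The projection of
$\Sigma$ on $\Om$ has one-dimensional Hausdorff measure zero. If $\om$ is
bounded in some $B(x,r)\times(t-r^2,t)$, then $(x,t)$ is regular. We recall the
reason for the second statement in Section 6.

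\smallskip\noindent
{\bf (F4)} (Interior smoothness; \cite{Ser}, \cite{RRS}.) If a weak solution in
$B(0,1)\times(-1,0)$ satisfies
$\|u\|_{L^\infty_tL^6_x}+\|\nabla u\|_{L^\infty_tL^2_x}\le k\le1$, then
$|\nabla^ju|\le C_jk$ in $B(0,\frac12)\times(-\frac14,0)$. Near a regular point
all the spatial derivatives of $u$ are bounded.

\smallskip
By weak continuity these bounds hold at every time, including the top one, and
the spatial derivatives of $u$ are continuous off $\Sigma$. Thus off $\Sigma$
the vorticity and its spatial derivatives are $C^1$ in $t$, and
\begin{equation}\label{vort}
P\om=-(u\cdot\nabla)\om+(\om\cdot\nabla)u .
\end{equation}

\noindent
{\bf (F5)} (Unique continuation; \cite[Section 4]{ESS}.) Let $w\in W^{2,1}_2$
satisfy $|Pw|\le C(|w|+|\nabla w|)$ in $B(x_0,R)\times(t',T)$, and let
$|w(x,t)|\le C_k(|x-x_0|+\sqrt{T-t})^k$ for every $k$. Then $w(\cdot,T)=0$ in
$B(x_0,R)$.

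\smallskip
The next two lemmas are proved in Section 6. The number $1/m(t)$ is a length on
which $u(t)$ is regular.

\begin{lemma}\label{lem1}
There is a lower semicontinuous integrable function
$m:[T/2,T]\to[1,\infty]$ with the following properties. If $m(t)<\infty$, then
$t$ is a starting time, $E(t)\le m(t)$, every point of $\Om\times\{t\}$ is
regular, and
\begin{equation}\label{scale}
|\nabla^ju(x,t)|\le\tfrac14\,m(t)^{1/2}r^{-j-1/2},\qquad j=0,1,2,
\end{equation}
whenever $0<r\le1/m(t)$ and $B(x,r)\subset\Om$. In particular
$|\om(x,t)|\le\frac12r^{-2}$ for such $x$ and $r$.
\end{lemma}

\begin{lemma}\label{lem2}
Let $m(t)<\infty$ and $B(x,d)\subset\Om$, and suppose that
$|\om(\cdot,t)|\le4d^{-2}$ in $B(x,d/2)$. Then, with an absolute constant $C$,
$$
|u(x,t)|^2+d^2|\nabla u(x,t)|^2\le C\,\frac{m(t)}d .
$$
\end{lemma}

\subsection{Decay near regular points}
Let
$$
\cO=\{x\in\Om:\ (x,T)\mbox{ is regular and }\om(\cdot,T)=0\mbox{ near }x\}.
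$$
This set is open, and it is not empty by (F3).

\begin{lemma}\label{lem3}
If $\overline{B(x_0,R)}\subset\cO$, then for some $t'<T$,
$$
\int_{t'}^T\int_{B(x_0,R)}(|\om|^2+|\nabla\om|^2)
\exp\Big(\frac{R^2-|x-x_0|^2}{8(T-t)}\Big)dxdt<\infty .
$$
\end{lemma}

\begin{proof}
Put $\phi=(R^2-|x-x_0|^2)/16$, $\theta=T-t+\ep$, $\va=\phi/\theta$,
$b=1/\theta$ and $\kappa=1$. Then $\nabla^2\va=-\frac b8{\rm Id}$ and
$$
K_\va-b(2|\nabla\va|^2+\pa_t\va+1)
=\theta^{-3}\big(\phi+\tfrac32|\nabla\phi|^2-\theta^2\big).
$$
Choose $R'>R$ such that the closure of $D=B(x_0,R')$ lies in $\cO$ and
$\phi+\frac32|\nabla\phi|^2>0$ on it. Then \eqref{convex} holds in
$D\times(t_-,T)$ if $T-t_-$ and $\ep$ are small.

Let $w=\chi(x)\eta(t)\om$, where $\chi\in C_0^\infty(D)$ equals $1$ on
$B(x_0,R)$, $\eta(t_-)=0$, and $\eta=1$ on some $[t',T]$. We have $w(T)=0$, and
$\gamma$ is proportional to $\theta$. So Theorem \ref{thm1} gives
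$$
\iint(|\nabla w|^2+|w|^2)e^{2\va}\le2\iint\theta|Pw|^2e^{2\va}.
$$
By \eqref{vort}, $|Pw|\le C(|w|+|\nabla w|)$ up to bounded terms containing
derivatives of $\chi$ or $\eta$. The first part is absorbed when $\theta$ is
small. On the support of the other terms, $\va$ is bounded above uniformly in
$\ep$. Now let $\ep\to0$.
\end{proof}

Since $\om$ is Lipschitz near regular points, Lemma \ref{lem3} shows that $\om$
vanishes to infinite order as $t\uparrow T$, locally uniformly in $\cO$. Hence
(F5) gives
\begin{equation}\label{closed}
\mbox{if $x\in\overline\cO\cap\Om$ and $(x,T)$ is regular, then $x\in\cO$.}
\end{equation}

\subsection{The front of the vorticity}
In this subsection and the next, $G$ is either a ball contained in $\Om$ or
$\Om$ itself. Put
$$
h(x)={\rm dist}(x,\pa G)\quad(x\in\overline G),\qquad G_a=\{h>a\}.
$$
Let $h_1\in(0,\frac12\max h)$ be such that $h$ is smooth on $\{0\le h\le2h_1\}$.
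There $|\nabla h|=1$ and $(\nabla^2h)\nabla h=0$. We assume that
\begin{equation}\label{core}
\{h\ge h_1\}\subset\cO .
\end{equation}
Then there is $T_1\in[T/2,T)$ such that $\{h\ge h_1\}\times[T_1,T]$ consists of
regular points and $|\om|<h^{-2}$ on this set.

For $t\in[T_1,T]$, call $a\in[0,h_1]$ \emph{admissible at time $t$} if all the
points of $G_a\times\{t\}$ are regular and
\begin{equation}\label{adm}
|\om(x,t)|\le(h(x)-a)^{-2}\quad\mbox{for }x\in G_a .
\end{equation}
The admissible numbers form a closed interval $[a(t),h_1]$. This defines the
position $a(t)$ of the front.

\begin{lemma}\label{lem4}
There is $C_0=C_0(G,h_1)$ such that
$$
a(t)\le a(t')+C_0\int_{t'}^tm\qquad\mbox{for }T_1\le t'<t\le T .
$$
\end{lemma}

\begin{proof}
Fix $t'$ and $\ep>0$. By (F3), the values of $h$ at the singular points in
$\{h\ge\ep\}\times[T_1,T]$ form a compact null set. Cover it by finitely many
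open intervals of total length less than $\ep$, and let $X$ be the complement of
their union in $[a(t')+\ep,\infty)$. Define
$$
\beta(t)=\sup\Big\{r:\ |X\cap[0,r]|\le C_0\int_{t'}^tm\Big\}.
$$
Thus $\beta$ moves through $X$ with speed $C_0m$ and jumps over the gaps. Its
values and its left limits lie in $X$, and
$$
a(t')+\ep\le\beta(t)\le a(t')+2\ep+C_0\int_{t'}^tm .
$$
It suffices to prove the following statement for all $t\in[t',T]$:
\begin{equation}\label{Pt}
\{h\ge\beta(t)\}\times\{t\}\mbox{ is regular, and }
(h-\beta(t))^2|\om|<1\mbox{ on this set.}
\end{equation}

The statement holds at $t'$. If it holds at some time, it holds slightly later,
by compactness and the monotonicity of $\beta$. So if it ever fails, it fails
at a first time $t_1>t'$. Put $\beta_1=\beta(t_1-)$. At time $t_1$, the points
with $h>\beta_1$ are regular by (F3), and those with $h=\beta_1$ are regular
because $\beta_1\in X$. Therefore $(h-\beta_1)^2|\om(t_1)|\le1$ on
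$\{h\ge\beta_1\}$, with equality at some point $x_1$. We have
$d:=h(x_1)-\beta_1>0$, and $h(x_1)<h_1$ by the choice of $T_1$.

At $(x_1,t_1)$ the smooth function $(h-\beta_1)^{-2}$ touches $|\om|$ from
above. Since $P|\om|\le-u\cdot\nabla|\om|+|\nabla u||\om|$, we get
\begin{equation}\label{upper}
\pa_t\log|\om|\le\frac C{d^2}+\frac{2|u|}d+|\nabla u|
\quad\mbox{at }(x_1,t_1).
\end{equation}
On the other hand, \eqref{Pt} gives, for $t<t_1$ close to $t_1$,
$$
\log\frac{|\om(x_1,t_1)|}{|\om(x_1,t)|}
\ge2\log\Big(1+\frac{\beta_1-\beta(t)}d\Big)
\ge2\log\Big(1+\frac{C_0}d\int_t^{t_1}m\Big).
$$
Since $m$ is lower semicontinuous, it follows that
\begin{equation}\label{lower}
\pa_t\log|\om|\ge2C_0m(t_1)/d\quad\mbox{at }(x_1,t_1).
\end{equation}
In particular $m(t_1)<\infty$. As $|\om(x_1,t_1)|=d^{-2}$, Lemma \ref{lem1}
forces $d>1/m(t_1)$. By Lemma \ref{lem2}, the right-hand side of \eqref{upper}
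is then at most $C'm(t_1)/d$, where $C'$ depends only on $G$ and $h_1$. With
$C_0=C'$ this contradicts \eqref{lower}.
\end{proof}

\subsection{The front reaches the boundary}

\begin{proposition}\label{prop}
Assume \eqref{core}. Then $G\subset\cO$. Moreover, for every
$\delta\in(0,\frac1{24}]$ there are times $t_n<T$ with $t_n\to T$ and numbers
$\Lambda_n\to\infty$ such that
$$
m(t_n)\le3\Lambda_n,\qquad
\sup\{|\om(x,t_n)|:\ h(x)\ge6\delta/\Lambda_n\}\to0 .
$$
\end{proposition}

\begin{proof}
{\bf First Step: decay at a fixed distance from the front.}
By Lemma \ref{lem4}, the limit $a_*=\lim_{t\uparrow T}a(t)$ exists and
$a(T)\le a_*$. So $G_{a_*}\times\{T\}$ is regular. Each component of $G_{a_*}$
meets $\{h\ge h_1\}$, and hence \eqref{closed} gives
\begin{equation}\label{clean}
G_{a_*}\subset\cO .
\end{equation}
We fix the constants
$$
C_2=1+9\max_{h\le2h_1}|\nabla^2h|,\qquad c_2=\frac{h_1}{32},\qquad
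\rho=\min\Big\{\frac1{800C_2},\frac{c_2}{7200}\Big\}.
$$
Let $h(x)\ge a_*+\rho$. Moving along $\nabla h$ if necessary, we find $x_0$
with $h(x_0)\ge a_*+h_1$ and $|x-x_0|\le h_1-\rho$. For $R=h_1-\rho/2$ we have
$\overline{B(x_0,R)}\subset G_{a_*}$ and $R^2-|x-x_0|^2>h_1\rho/4$. Lemma
\ref{lem3} and compactness give, for some $t'<T$,
\begin{equation}\label{far}
\int_{t'}^T\int_{\{h\ge a_*+\rho\}}(|\om|^2+|\nabla\om|^2)
e^{c_2\rho/(T-t)}dxdt<\infty .
\end{equation}

\smallskip\noindent
{\bf Second Step: choice of a time.}
The function $F(t)=(2C_0+1)\int_{T_1}^tm-a(t)$ is bounded. By Lemma
\ref{lem4}, for $t'<t$,
$$
F(t)-F(t')\ge\max\Big\{|a(t)-a(t')|,\ \int_{t'}^tm\Big\}.
$$
For large $n$ put $\tau=2^{-n}$ and $F_n=F(T-\tau)-F(T-4\tau)$. Then
$\sum F_n<\infty$. Since $\sum1/(n\log n)=\infty$, we have $F_n\,n\log n\to0$
along a subsequence. From now on $n$ is large and belongs to this subsequence,
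and we mostly omit it from the notation.

Apply the weak type inequality for the Hardy--Littlewood maximal function to
the measure $dF$ on $(T-4\tau,T-\tau)$. It gives $t_0\in[T-3\tau,T-2\tau]$ such
that $|F(t)-F(t_0)|\le CF_n|t-t_0|/\tau$ for $|t-t_0|<\tau$. With
$\Lambda=(CF_n+n^{-2})/\tau$ we obtain
\begin{equation}\label{good}
|a(t)-a(t_0)|\le\Lambda|t-t_0|,\qquad
\Big|\int_{t_0}^tm\Big|\le\Lambda|t-t_0|\qquad(|t-t_0|<\tau).
\end{equation}
Put
$$
s=\frac{200\rho}\tau,\qquad \nu=\frac\Lambda s,\qquad
\Gamma=2\log\frac1\nu,\qquad d_1=\frac\delta\Lambda .
$$
Then $cn^{-2}\le\nu=o(1/(n\log n))$. Consequently
\begin{equation}\label{small}
\Gamma\to\infty,\qquad \nu\Gamma n\to0,\qquad
\tau\le d_1\le n^2\tau,\qquad sd_1=\frac\delta\nu .
\end{equation}

We use the variables
$$
d=h(x)-a(t_0),\qquad y=s(t-t_0),\qquad z=y/d,\qquad \zz=(1+z^2)^{1/2}.
$$
Let $Z=\ep_0/\nu$, where $\ep_0\in(0,\frac14]$ will be fixed below, and let
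\begin{align*}
Q&=\{d_1\le d\le4\rho,\ |z|\le Z,\ |y|\le150\rho\},\\
Q^*&=\{d_1/2<d<5\rho,\ |z|<2Z,\ |y|<200\rho\}.
\end{align*}
In $Q^*$ we have $|a(t)-a(t_0)|\le\nu|y|\le d/2$, so that $h-a(t)\ge d/2$. Thus
$Q^*$ consists of regular points. Also $sd\ge1$ there. By \eqref{adm} and Lemma
\ref{lem2}, almost everywhere in $Q^*$,
\begin{equation}\label{coef}
|\om|\le\frac4{d^2},\qquad |u|^2\le C\frac{m(t)}d,\qquad
|\nabla u|^2\le Cs^2\frac{m(t)}d .
\end{equation}

\smallskip\noindent
{\bf Third Step: the weight.}
Let $M\ge1$ be a constant, to be fixed in the Fourth Step. Put
$\mu(y)=s^{-1}m(t_0+y/s)$ for $|y|<200\rho$, and $\mu(y)=0$ otherwise. By
\eqref{good}, $\int_{-r}^r\mu\le2\nu r$ for all $r>0$. We take
$\va=s\Phi(d,y)$ with $\Phi=\Phi_0+\Phi_1+\Phi_2$, where
\begin{align*}
\Phi_0&=d+\frac{d^2}{100\rho}-\frac{y^2}{1000\rho},\\
\Phi_1&=-\frac{11M}2\int_\R\mu(y')e^{-|y-y'|/d}dy',\\
\Phi_2&=M_1\nu\,d\,\big(\zz\log\zz-\Gamma\zz+12\Gamma\log d\big).
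\end{align*}
The term $\Phi_1$ supplies convexity at the times when $m$ is large. The term
$\Phi_2$ pays for the errors made by $\Phi_1$ and makes $\Phi$ negative near
$|z|=Z$. The constants are chosen in the order $M$, $M_1$, $\ep_0$, and then
$n$ is taken large. In this step $C$ does not depend on any of them.

The bound on $\mu$ gives
$$
\int_\R\mu(y')\Big(\frac{|y-y'|}d\Big)^ke^{-|y-y'|/d}dy'\le C_k\nu d\zz,
\qquad k\ge0 .
$$
Also $\pa_y^2\Phi_1=11M\mu(y)/d+\Phi_1/d^2$. Hence
\begin{equation}\label{Phi1}
\begin{aligned}
&|\pa_d^j\pa_y^i\Phi_1|\le CM\nu\zz d^{1-i-j}\qquad(i\le1,\ j\le4),\\
&|\pa_y^2\Phi_1-11M\mu/d|\le CM\nu\zz/d .
\end{aligned}
\end{equation}

For $\xi\in[1,3]$ write $H_\xi=\pa_y^2+2\xi\pa_y\pa_d+\xi^2\pa_d^2$. For any
function $g$,
$$
H_\xi\big(d\,g(z)\big)=g''(z)(1-\xi z)^2/d,\qquad
\pa_d^2\big(d\,g(z)\big)=g''(z)z^2/d .
$$
We have $(\zz\log\zz)''\ge\zz^{-1}$, $\zz''=\zz^{-3}$, and
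$\frac12\zz^2-\frac32\le(1-\xi z)^2\le10\zz^2$. For $\Gamma\ge1$ this gives
$$
H_\xi\Phi_2\ge\frac{M_1\nu}d\Big(\frac\zz2-\frac32-10\Gamma+12\Gamma\Big)
\ge\frac{M_1\nu\zz}{2d},\qquad
\pa_d^2\Phi_2\ge\frac{M_1\nu\zz}d .
$$
We fix $M_1$ as a large multiple of $M$. Then \eqref{Phi1} yields
\begin{equation}\label{hess}
\pa_d^2\Phi\ge0,\qquad
H_\xi\Phi\ge11M\frac{\mu(y)+\nu}d+\frac1{100\rho}\qquad(1\le\xi\le3).
\end{equation}

In $Q$ we have $\nu\zz\le\ep_0+\nu$, $\log\zz\le\Gamma/2$ and $|\log d|\le Cn$.
Since $\pa_d(d\zz\log\zz)=(\log\zz-z^2)/\zz$ and $\pa_d(d\zz)=1/\zz$, we find
$$
|\pa_y\Phi_2|+d^{j-1}|\pa_d^j\Phi_2|\le CM_1(\nu\zz+\nu\Gamma n),
\qquad1\le j\le4 .
$$
We now fix $\ep_0\le1/(16M)$ with $M_1\ep_0$ sufficiently small. By
\eqref{small} and \eqref{Phi1}, for large $n$ we have in $Q$
\begin{equation}\label{first}
|\pa_d\Phi-1|\le\tfrac1{10},\qquad|\pa_y\Phi|\le1,\qquad
|\pa_d^j\Phi|\le Cd^{1-j}\quad(1\le j\le4),
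\end{equation}
and
\begin{equation}\label{value}
\Big|\Phi-d+\frac{y^2}{1000\rho}+M_1\nu d\zz(\Gamma-\log\zz)\Big|
\le\frac d{10}.
\end{equation}

We translate these bounds to $\va$. By \eqref{hess} and \eqref{first},
\begin{equation}\label{w1}
\nabla^2\va\ge-\tfrac18C_2s\,{\rm Id},\qquad
2|\nabla\va|^2+\pa_t\va+s^2\le5s^2\qquad\mbox{in }Q.
\end{equation}
Moreover $K_\va=s^3H_\xi\Phi-\Delta^2\va$ with $\xi=2\pa_d\Phi\in[1,3]$, and
$$
|\Delta^2\va|\le Csd^{-3}\le Cs^3\nu^2\delta^{-2}d^{-1}\le s^3\nu/d
$$
for large $n$. Since $1/(100\rho)\ge5C_2$, we conclude that
\begin{equation}\label{w2}
K_\va\ge5s^2\Big(2M\frac{m(t)+\Lambda}d+C_2s\Big)
\qquad\mbox{almost everywhere in }Q .
\end{equation}

\smallskip\noindent
{\bf Fourth Step: application of Theorem \ref{thm1}.}
Let $\zeta$ be a product of fixed cut-off functions of $d/d_1$, $d/\rho$, $z/Z$
and $y/\rho$, which is supported in $Q$ and equals $1$ on
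$$
Q_0=\{2d_1\le d\le3\rho,\ |z|\le Z/2,\ |y|\le100\rho\}.
$$
For $w=\zeta\om$, equation \eqref{vort} becomes
$$
Pw=-(u\cdot\nabla)w+(w\cdot\nabla)u+\mathcal R,\qquad
\mathcal R=(P\zeta+u\cdot\nabla\zeta)\om-2(\nabla\zeta\cdot\nabla)\om .
$$

Take a dyadic partition $\sum_j\chi_j^2=1$, where $\chi_j=\chi(d/r_j)$,
$r_j=2^{-j}$ and $\chi\in C_0^\infty(\frac12,2)$. We apply Theorem \ref{thm1}
to $w_j=\chi_jw$ with $\kappa=s$, $D=\{d_1/2<d<5\rho\}$ and
$$
I_j=\{t:\ |y|<\min(200\rho,2Zr_j)\},\qquad
b_j(t)=M\frac{m(t)+\Lambda}{r_j}+C_2s .
$$
Condition \eqref{convex} follows from \eqref{w1} and \eqref{w2}. By
\eqref{good},
$$
\int_{I_j}b_j\le8M\ep_0+400C_2\rho\le1,
$$
so that $e^{-1}\le\gamma\le1$.

Put $W=d^{-1}(m+\Lambda)(|\nabla w|^2+s^2|w|^2)$. We have
$\sum_j|\nabla w_j|^2\ge|\nabla w|^2$. Using \eqref{coef}, $d^{-1}\le s$ and
$d^{-1}\le\Lambda/\delta$, we also have
$$
\sum_j|Pw_j|^2\le2|Pw|^2+C(d^{-2}|\nabla w|^2+d^{-4}|w|^2)
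\le C_3(|\mathcal R|^2+\delta^{-1}W),
$$
where $C_3$ depends only on $G$ and $h_1$. Summation over $j$ gives
$$
\frac M2\iint We^{2\va}\le6C_3\iint(|\mathcal R|^2+\delta^{-1}W)e^{2\va}.
$$
We fix $M=12C_3/\delta+2$. This is consistent with the order of the choices,
because $C_3$ does not depend on $M$, $M_1$, $\ep_0$ or $n$. Since
$W\ge|w|^2$, we obtain
\begin{equation}\label{carl}
\iint|w|^2e^{2\va}\le6C_3\iint_{Q\setminus Q_0}|\mathcal R|^2e^{2\va}.
\end{equation}

Multiply \eqref{vort} by $\tilde\zeta^2\om$, where $\tilde\zeta$ is a cut-off
function of the same type as $\zeta$, supported in $Q^*$ and equal to $1$ on
$Q$. This gives
$$
\iint_Q|\nabla\om|^2\le C\iint_{Q^*}
\big(|\pa_t\tilde\zeta|+|\nabla\tilde\zeta|^2+|u|^2+|\nabla u|\big)|\om|^2 .
$$
By \eqref{coef}, $m\in L^1$ and $d_1\ge\tau$, it follows that
$\iint|\mathcal R|^2\le\tau^{-k_0}$ for some $k_0$ independent of $n$.

Every point of $Q\setminus Q_0$ falls under one of four cases, in which we use
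\eqref{value}.
\begin{itemize}
\item If $d\le2d_1$, then $\Phi\le2.2\,d_1$.
\item If $|z|\ge Z/2$, then $\Phi\le d\,(1.1-M_1\ep_0\Gamma/4)\le0$, because
$\Gamma\to\infty$.
\item If $|y|\ge100\rho$, then $\Phi\le4.4\rho-10\rho<0$.
\item If $d\ge3\rho$, then $h\ge a_*+\rho$, because $a(t_0)\to a_*$. Here $u$
is bounded independently of $n$, and
$2\va\le9\rho s\le c_2\rho/(4\tau)\le c_2\rho/(T-t)$. By \eqref{far}, this part
contributes at most a fixed power of $1/\tau$ to \eqref{carl}.
\end{itemize}
After increasing $k_0$, the right-hand side of \eqref{carl} is therefore at
most $\tau^{-k_0}e^{4.4sd_1}$.

The set $\{4d_1\le d\le3\rho,\ |y|\le d_1\}$ lies in $Q_0$, and on it
\eqref{value} gives $\Phi\ge0.8\,d\ge3.2\,d_1$ for large $n$. Hence the
integral of $|\om|^2$ over this set is at most
$\tau^{-k_0}e^{-2sd_1}=\tau^{-k_0}e^{-2\delta/\nu}$. Since $\nu n\to0$, this is
$O(\tau^k)$ for every $k$. For $d\ge3\rho$ we use \eqref{far} again.
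Altogether,
\begin{equation}\label{tiny}
\int_{|t-t_0|\le d_1/s}\int_{\{d\ge4d_1\}}|\om|^2dxdt=O(\tau^k)
\quad\mbox{for every }k .
\end{equation}

\smallskip\noindent
{\bf Fifth Step: conclusion.}
The time interval in \eqref{tiny} has length at least $c\tau^2$, and the mean of
$m$ over it is at most $\Lambda$. By Chebyshev's inequality it contains a time
$t_n$ with $m(t_n)\le3\Lambda$ and
$\int_{\{d\ge4d_1\}}|\om(t_n)|^2dx=O(\tau^k)$ for every $k$. Estimate
\eqref{scale} with $r=d_1$ gives $|\nabla\om(t_n)|\le\tau^{-3}$ on
$\{d\ge4d_1\}$. Hence $\om(t_n)\to0$ uniformly on $\{d\ge5d_1\}$. By
\eqref{good}, $|a(t_n)-a(t_0)|\le d_1$, and so
\begin{equation}\label{sup}
\sup\{|\om(x,t_n)|:\ h(x)\ge a(t_n)+6d_1\}\to0 .
\end{equation}

We claim that $a'=\max\{0,a(t_n)-d_1\}$ is admissible at time $t_n$. All the
points of $\Om\times\{t_n\}$ are regular. Let $x\in G_{a'}$ and $r=h(x)-a'$. If
$r\le1/m(t_n)$, then $|\om(x,t_n)|\le r^{-2}$ by Lemma \ref{lem1}. Otherwise
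$r>1/(3\Lambda)\ge8d_1$, and \eqref{sup} gives
$|\om(x,t_n)|\le(\max h)^{-2}\le r^{-2}$ for large $n$. This proves the claim.

Since $a(t_n)$ is the least admissible number, we must have $a(t_n)=0$. Hence
$a_*=0$, and the proposition follows from \eqref{clean} and \eqref{sup}.
\end{proof}

\subsection{Completion of the proof}
First take $G=B(x_0,R)\subset\Om$ and $h_1=R/3$. Proposition \ref{prop} says
that $\overline{B(x_0,2R/3)}\subset\cO$ implies $B(x_0,R)\subset\cO$. By
iteration, $\cO$ contains every ball in $\Om$ whose centre is in $\cO$. So $\cO$
is closed in $\Om$, and therefore $\cO=\Om$.

It remains to deal with the wall. We may now take $G=\Om$, with any sufficiently
small $h_1$. We use the no-slip condition through the next lemma.

\begin{lemma}\label{lem5}
Let $h={\rm dist}(\cdot,\pa\Om)$. There is $C>0$ such that for all
$v\in H^1_{0,\sigma}$ and $0<\ep\le h_1$,
$$
\|v\|_{L^3(\Om)}\le C\ep^{1/2}\|\nabla v\|
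+C\|\rot v\|_{L^2(\{h\ge\ep\})}.
$$
\end{lemma}

\begin{proof}
Let $g\in C_0^\infty(\Om;\R^3)$ and $\psi=\rot(-\Delta)^{-1}g$, with the
Newtonian potential of $\R^3$. Then $g-\rot\psi$ is a gradient. Since $v$ is
divergence-free and vanishes on $\pa\Om$,
$$
\int_\Om v\cdot g\,dx=\int_\Om\rot v\cdot\psi\,dx .
$$
The Calder\'on--Zygmund inequality gives
$\|\psi\|_{W^{1,3/2}(\Om)}\le C\|g\|_{L^{3/2}}$. The space $W^{1,3/2}(\Om)$
embeds in $L^2(\Om)$, and it has traces in $L^2(\{h=r\})$, uniformly for
$0\le r\le h_1$. Thus
$$
\|\psi\|\le C\|g\|_{L^{3/2}},\qquad
\|\psi\|_{L^2(\{h<\ep\})}\le C\ep^{1/2}\|g\|_{L^{3/2}}.
$$
Split the integral at $h=\ep$ and take the supremum over $g$.
\end{proof}

Apply Proposition \ref{prop} with $G=\Om$, and then Lemma \ref{lem5} with
$v=u(t_n)$ and $\ep=6\delta/\Lambda_n$. Since $E(t_n)\le3\Lambda_n$,
$$
\|u(t_n)\|_{L^3(\Om)}\le C\delta^{1/2}+o(1),
$$
with $C$ independent of $\delta$. For small $\delta$ and large $n$ this is less
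than $\ep_1$. By Lemma \ref{lem1} and (F1), $u$ is strong on $[t_n,\infty)$. In
particular $u(T)\in H^1_{0,\sigma}$. As $\rot u(T)=0$ in $\Om$, we get
$u(T)=0$, and (F2) gives $u=0$ on $[t_n,T]$.

Finally let $T_*=\inf\{t\ge0:\ u=0\mbox{ on }[t,T]\}$. By weak continuity,
$u(T_*)=0$. If $T_*>0$, the whole argument applies with $T_*$ in place of $T$
and contradicts the definition of $T_*$. So $T_*=0$ and $u_0=0$.
\hfill$\blacksquare$

\section{Proof of Theorem 3}

\noindent
{\bf First Step: bounded time intervals.}
We claim that for every $T'>0$ there is $c>0$ such that $\|u(t)\|\ge c$ on
$[0,T']$ for all the solutions with $u_0\in\mathcal K$. Otherwise there are
such solutions $u^k$ and times $t_k\to T\in[0,T']$ with
$u^k(0)\to u_0\in\mathcal K$ and $\|u^k(t_k)\|\to0$.

We use the standard compactness of the class \cite{CKN}, \cite{Lin}. Along a
subsequence and on bounded time intervals, $u^k$ converges to some $u$ in
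$C_wL^2_\sigma$, weakly in $L^2_tH^1_x$, and strongly in $L^3_{x,t}$. By
\cite{SW}, the pressures with mean zero are bounded in $L^{5/3}(\Om\times J)$
for each compact $J\subset(0,\infty)$. Hence \eqref{NS} and \eqref{LEI} pass to
the limit. So does \eqref{EI}, because $u^k(t')\to u(t')$ in $L^2$ for $t'=0$
and, along a further subsequence, for almost every $t'$. Thus $u$ is a suitable
Leray--Hopf solution with $u(0)\ne0$ and $u(T)=0$. This contradicts Theorem
\ref{thm2}.

\smallskip\noindent
{\bf Second Step: large times.}
Let $A$ be the Stokes operator. Strong solutions satisfy
$E'+\|Au\|^2\le CE^3$ and $\|Au\|^2\ge c'E$. So there is $\ep_2>0$ such that,
if $t'$ is a starting time with $E(t')\le\ep_2$, then $u$ is strong on
$[t',\infty)$ and $E'+\frac12\|Au\|^2\le0$ there. In that case
$$
\int_{t'}^\infty\|u\|_{L^\infty}^2dt\le C\int_{t'}^\infty\|Au\|^2dt\le C\ep_2 .
$$
By \eqref{EI}, such a time exists in $[0,T']$, where
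$T'=\max_{\mathcal K}\|u_0\|^2/\ep_2$. The First Step gives $\|u(t')\|\ge c$,
so that $N(t')\le\ep_2/c^2$. By (F2), $N\le C$ on $[t',\infty)$, and
$\|u(t)\|\ge ce^{-C(t-t')}$ there. This proves (i).

On $[t',\infty)$, $u$ is a non-zero global strong solution. For such solutions,
statement (ii) is the theorem of Foias and Saut \cite{FS}.
\hfill$\blacksquare$

\section{Concluding Remarks}

\subsection{The local energy inequality}
In the proof of Theorem \ref{thm2}, condition \eqref{LEI} is used only through
(F3). It provides a first regular point at time $T$, and it prevents the front
from jumping at singular times. We do not know whether the theorem holds for
Leray--Hopf solutions without \eqref{LEI}. Some restriction on the class is to
be expected: on the torus, Buckmaster and Vicol \cite{BV} constructed non-zero
weak solutions of finite energy with compact support in time.

\subsection{Two solutions}
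Theorem \ref{thm2} is backward uniqueness for the state of rest. We do not
prove that two suitable Leray--Hopf solutions which agree at time $T$ agree
before $T$. The vorticity equation for their difference contains the difference
of the velocities, which is not controlled locally by its rotation. Lemma
\ref{lem3} is then not available.

\subsection{The constants}
The constants in Theorem \ref{thm3} (i) come from compactness, and we have no
explicit bound for them.

\section{Appendix. Proofs of the auxiliary statements}

\noindent
{\bf Proof of Lemma \ref{lem1}.}
Let $c_0\in(0,1]$ be small, with $c_0^2\le4c_1$, and choose $j_0\ge0$ with
$4^{-j_0}\le T/4$. Let $m(t)$ be the least number $2^j$, $j\ge j_0$, such that
$$
E\le c_02^j\quad\mbox{almost everywhere in }(t-4^{-j},t),
$$
and let $m(t)=\infty$ if there is none. If this property holds for $j$, it holds
for $j+1$. So $m(t)>2^j$ exactly when $(t-4^{-j},t)\cap\{E>c_02^j\}$ has
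positive measure. This is an open condition on $t$, and hence $m$ is lower
semicontinuous.

Put $Y_j=c_02^{j-1}$ and $A_j=\{t>0:\ E(t)>Y_j\}$. Suppose $m(t)>2^j$. Then
$E(t_1)>2Y_j$ for some $t_1\in(t-4^{-j},t)$. Since $c_1Y_j^{-2}\ge4^{-j}$, (F1)
shows that every starting time in $(t_1-4^{-j},t_1)$ belongs to $A_j$. Hence
$|A_j\cap(t-2\cdot4^{-j},t)|\ge4^{-j}$. Integrating in $t$, we get
$|\{m>2^j\}|\le2|A_j|$. Therefore
$$
\int_{T/2}^Tm\le2^{j_0}T+\sum_{j\ge j_0}2^{j+1}|A_j|
\le2^{j_0}T+\frac C{c_0}\int_0^\infty E<\infty .
$$

Let $m(t)<\infty$. By weak continuity, $E\le c_0m(t)$ on all of
$[t-m(t)^{-2},t]$. By (F1), $u$ is strong in a neighbourhood of $t$. So $t$ is a
starting time and $\Om\times\{t\}$ is regular. Let $r\le1/m(t)$ and
$B(x,r)\subset\Om$, and rescale $B(x,r)\times(t-r^2,t)$ to the unit cylinder.
By the Sobolev inequality, (F4) applies with $k=C(c_0m(t)r)^{1/2}$. This gives
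\eqref{scale} if $c_0$ is small enough.
\hfill$\blacksquare$

\medskip\noindent
{\bf Proof of Lemma \ref{lem2}.}
Write $m=m(t)$. If $md\le1$, use \eqref{scale} with $r=d$. Suppose $md>1$.
Choose a cut-off function $0\le\chi\le1$ supported in $B(x,d/2)$ and equal to
$1$ on $B(x,d/4)$. Since $\Delta u=-\rot\om$, the field
$u-\rot(-\Delta)^{-1}(\chi\om)$ is harmonic in $B(x,d/4)$. The interior
estimates for harmonic functions and $\|u(t)\|_{L^6}\le Cm^{1/2}$ give
$$
|u(x,t)|\le C(m^{1/2}d^{-1/2}+d^{-1}).
$$
Splitting the singular integral at a radius $r\le d/4$, we also get
$$
|\nabla u(x,t)|\le C\Big(m^{1/2}d^{-3/2}+d^{-2}\log\frac dr
+r\sup_{B(x,r)}|\nabla\om(t)|\Big).
$$
By \eqref{scale} with radius $1/(2m)$, we have $|\nabla\om(t)|\le Cm^3$ in
$B(x,d/4)$. Take $r=1/(4m^3d^2)$. The last two terms are then at most
$Cd^{-2}(1+\log(md))\le Cd^{-2}(md)^{1/2}$. Since also $d^{-1}\le(m/d)^{1/2}$,
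the lemma follows.
\hfill$\blacksquare$

\medskip\noindent
{\bf The second statement of (F3).}
Let $Q_r=B(x,r)\times(t-r^2,t)$ and
$$
\mathcal C(r)=r^{-2}\int_{Q_r}|u|^3,\qquad
\mathcal D(r)=r^{-2}\int_{Q_r}|p|^{3/2}.
$$
If $\om$ is bounded in some $Q_r$, then $u$ is bounded in $Q_{r/2}$, by
$\Delta u=-\rot\om$ and $u\in L^\infty_tL^2_x$. So $\mathcal C(r)\to0$ as
$r\to0$. The usual pressure estimate
$\mathcal D(\theta r)\le C\theta\mathcal D(r)+C\theta^{-2}\mathcal C(r)$, valid
for $0<\theta\le1$, then gives $\mathcal D(r)\to0$. For small $r$, the sum
$\mathcal C(r)+\mathcal D(r)$ is thus strictly below the threshold in the
$\ep$-regularity theorem of \cite{CKN}, \cite{Lin}. It stays below the threshold
when $Q_r$ is shifted slightly forward in time. Hence $u$ is bounded in a full
neighbourhood of $(x,t)$.
\hfill$\blacksquare$

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems
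for solutions of differential equations in a Hilbert space,
Comm. Pure Appl. Math. 20 (1967).

\bibitem{AB} D. Albritton and T. Barker, Localised necessary conditions for
singularity formation in the Navier--Stokes equations with curved boundary,
J. Differential Equations 269 (2020).

\bibitem{BT} C. Bardos and L. Tartar, Sur l'unicit\'e r\'etrograde des
\'equations paraboliques et quelques questions voisines,
Arch. Rational Mech. Anal. 50 (1973).

\bibitem{BP} T. Barker and C. Prange, Quantitative regularity for the
Navier--Stokes equations via spatial concentration,
Comm. Math. Phys. 385 (2021).

\bibitem{BV} T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to the
Navier--Stokes equation, Ann. of Math. 189 (2019).

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of
suitable weak solutions of the Navier--Stokes equations,
Comm. Pure Appl. Math. 35 (1982).

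\bibitem{EKPV} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, Hardy's
uncertainty principle, convexity and Schr\"odinger evolutions,
J. Eur. Math. Soc. 10 (2008).

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak,
$L_{3,\infty}$-solutions of the Navier--Stokes equations and backward
uniqueness, Russian Math. Surveys 58 (2003).

\bibitem{FGT} C. Foias, C. Guillop\'e and R. Temam, New a priori estimates for
Navier--Stokes equations in dimension 3,
Comm. Partial Differential Equations 6 (1981).

\bibitem{FHS} C. Foias, L. Hoang and J.-C. Saut, Navier and Stokes meet
Poincar\'e and Dulac, arXiv:1711.07184.

\bibitem{FS} C. Foias and J.-C. Saut, Asymptotic behavior, as $t\to+\infty$, of
solutions of Navier--Stokes equations and nonlinear spectral manifolds,
Indiana Univ. Math. J. 33 (1984).

\bibitem{GM} Y. Giga and T. Miyakawa, Solutions in $L_r$ of the Navier--Stokes
initial value problem, Arch. Rational Mech. Anal. 89 (1985).

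\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade
construction of nonunique Leray--Hopf solutions to the unforced 3D
Navier--Stokes equations, arXiv:2611.06117.

\bibitem{ILY} O. Y. Imanuvilov, L. Lorenzi and M. Yamamoto, Carleman estimate
for the Navier--Stokes equations and applications, arXiv preprint (2021).

\bibitem{KT} H. Koch and D. Tataru, Carleman estimates and unique continuation
for second order parabolic equations with nonsmooth coefficients,
Comm. Partial Differential Equations 34 (2009).

\bibitem{LYY} Z. Lei, Z. Yang and C. Yuan, Backward uniqueness for 3D
Navier--Stokes equations with non-trivial final data and applications,
arXiv:2311.02429.

\bibitem{Lin} F. Lin, A new proof of the Caffarelli--Kohn--Nirenberg theorem,
Comm. Pure Appl. Math. 51 (1998).

\bibitem{Ma} K. Masuda, On the analyticity and the unique continuation theorem
for solutions of the Navier--Stokes equation, Proc. Japan Acad. 43 (1967).

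\bibitem{MS} A. Mikhailov and T. Shilkin, $L_{3,\infty}$-solutions to the
3D-Navier--Stokes system in a domain with a curved boundary,
J. Math. Sci. 143 (2007).

\bibitem{NP} J. Neustupa and P. Penel, Regularity of a suitable weak solution
to the Navier--Stokes equations as a consequence of regularity of one velocity
component, in Applied Nonlinear Analysis, Kluwer/Plenum, 1999.

\bibitem{RRS} J. C. Robinson, J. L. Rodrigo and W. Sadowski,
The Three-Dimensional Navier--Stokes Equations, Cambridge Univ. Press, 2016.

\bibitem{Se} G. Seregin, On smoothness of $L_{3,\infty}$-solutions to the
Navier--Stokes equations up to boundary, Math. Ann. 332 (2005).

\bibitem{Ser} J. Serrin, On the interior regularity of weak solutions of the
Navier--Stokes equations, Arch. Rational Mech. Anal. 9 (1962).

\bibitem{SW} H. Sohr and W. von Wahl, On the regularity of the pressure of weak
solutions of Navier--Stokes equations, Arch. Math. 46 (1986).

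\bibitem{T1} T. Tao, Localisation and compactness properties of the
Navier--Stokes global regularity problem, Anal. PDE 6 (2013).

\bibitem{T2} T. Tao, Quantitative bounds for critically bounded solutions to
the Navier--Stokes equations, Proc. Sympos. Pure Math. 104 (2021).

\end{thebibliography}

\end{document}
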